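\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\begin{abstract}
The Schr\"odinger propagator of a single particle preserves phase-space concentration, because its matrix with respect to wave packets decays away from the classical flow. We prove that concentration is also preserved in interacting Bose and Fermi gases of positive density in $\R^d$, $d\le3$, with bounds independent of the number of particles. The pair potential is smooth, compactly supported and superstable, and its strength is arbitrary. There is no ultraviolet cutoff, and the initial state need not be translation invariant or close to equilibrium. It follows that the time evolution has a thermodynamic limit, that this limit is the unique tempered solution of the von Neumann equation, and that it has a polynomial light cone. This is a quantum counterpart of the theorems of Lanford, Fritz--Dobrushin and Caglioti--Marchioro--Pulvirenti on infinite classical systems.
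\end{abstract}

\title[Infinitely Many Interacting Particles]{Phase-Space Concentration and the Schr\"odinger Equation for Infinitely Many Interacting Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Cordero, Gr\"ochenig, Nicola and Rodino \cite{CGNR} proved that a quadratic Hamiltonian with a perturbation $\sigma$ in the Sj\"ostrand class generates operators whose matrix with respect to phase-space shifts is concentrated along the classical flow. Hence the Schr\"odinger equation preserves phase-space concentration. Their bounds are exponential in the norm of $\sigma$. For $N$ interacting particles this norm is at least of order $N^2$, and nothing remains of the bounds as $N\to\infty$.

In this paper we ask whether concentration is preserved in a gas of positive density. The danger is that energy from a large region gathers in one place and accelerates a few particles, which then carry it over still larger distances. This danger is also the obstacle in an old problem of quantum statistical mechanics, the construction of the time evolution of an infinite continuous system with a local pair interaction (see \cite[Section 6.3]{BR}). We rule it out in dimension $d\le 3$ and construct the evolution.

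Let $\cF$ be the Bose or the Fermi Fock space over $L^2(\R^d)$. On its $N$-particle sector we consider
\begin{equation}\label{H}
H=\sum_{j}\Big(-\tfrac12\Delta_{x_j}+V(x_j)\Big)+\sum_{j<l}W(x_j-x_l).
\end{equation}
The potential $V$ is real and belongs to $C_b^\infty(\R^d)$, the intersection of the weighted Sj\"ostrand classes. The interaction $W\in C_c^\infty(\R^d)$ is real, even and \emph{superstable} \cite{Ru70}: there are $c_0,C_0>0$ such that
\begin{equation}\label{ss}
\sum_{j\ne l}W(x_j-x_l)\ge c_0\,\#\{(j,l):|x_j-x_l|\le\sqrt d\}-C_0N
\end{equation}
for all $N$ and all $x_1,\dots,x_N$. This holds whenever $W\ge0$ and $W(0)>0$, and it also allows attractive parts.

We measure concentration with a local cosine basis $\varphi_{a,k}$, $a\in\Z^d$, $k\in\mathbb N_0^d$ (Section \ref{seccos}). This is an orthonormal basis of smooth wave packets with position $a$ and momenta $(\pm\pi k_1,\dots,\pm\pi k_d)$, up to bounded errors. Let $c(f)$ denote the annihilation operators, and set
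\[
\cN_{a,k}=c^*(\varphi_{a,k})c(\varphi_{a,k}),\qquad \cK_a=\sum_k\la k\ra^2\cN_{a,k}.
\]
Thus $\cK_a$ measures the number and the kinetic energy of the particles near $a$.

For a finite set $\Lambda\subset\Z^d$ let $\fh_\Lambda$ be the closed span of the $\varphi_{a,k}$ with $a\in\Lambda$, let $\cF_\Lambda\subset\cF$ be its Fock space, and let $\fA_\Lambda\simeq B(\cF_\Lambda)$ be the corresponding algebra of observables. A \emph{state} $\omega$ is a consistent family of density matrices $\rho_\Lambda$ on the spaces $\cF_\Lambda$, that is, a locally normal state. It may contain infinitely many particles. In the Fermi case all states and observables are understood to be even. We write $\|\omega-\omega'\|_\Lambda$ for the trace norm of $\rho_\Lambda-\rho'_\Lambda$, and $\Lambda_L=\Z^d\cap[-L,L]^d$.

\begin{definition}\label{deftemp}
A state $\omega$ is \emph{tempered} if
\begin{equation}\label{temp}
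\sup_{a\in\Z^d}\omega(\cK_a^m)<\infty\qquad\text{for every }m\in\mathbb N.
\end{equation}
A \emph{tempered solution} is a family of states $\omega_t$, $t\in\R$, which satisfies \eqref{temp} uniformly on bounded time intervals and for which $\omega_t(A)$ is continuous in $t$ and
\begin{equation}\label{vN}
\omega_t(A)=\omega_0(A)+i\int_0^t\omega_s([H,A])\,ds
\end{equation}
for all finite $\Lambda$ and all $A\in\fA_\Lambda$.
\end{definition}

Only finitely many local terms of $H$ contribute to the commutator, as we explain in Section \ref{secinf}. Examples of tempered states are Fermi seas of any density, ideal Fermi gases at any temperature, ideal Bose gases with negative chemical potential, and condensates with an arbitrary wave function in $C_b^\infty$.

Each $\rho_\Lambda$ is a density matrix on $\cF$ and has the ordinary evolution $\rho_{\Lambda,t}=e^{-itH}\rho_\Lambda e^{itH}$. Our main result is the following.

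\begin{theorem}[Dynamics of infinite systems]\label{main}
Let $d\le3$ and let $\omega$ be a tempered state of bosons or fermions. There is an absolute constant $\theta$ for which the following hold.

(i) As $\Lambda\uparrow\Z^d$, the states $\rho_{\Lambda,t}$ converge to a state $\omega_t$ in each seminorm $\|\cdot\|_X$, uniformly for $t$ in bounded sets.

(ii) The family $\omega_t$ is the only tempered solution with $\omega_0=\omega$. In particular $(\omega_s)_t=\omega_{s+t}$.

(iii) For all $m\in\mathbb N$ and $t\in\R$,
\[
\sup_a\omega_t(\cK_a^m)\le C_m\la t\ra^{\theta m}.
\]

(iv) If a second tempered state $\omega'$ agrees with $\omega$ on $\fA_{\Lambda_L}$ and $L\ge\la t\ra^\theta$, then
\[
\|\omega_t-\omega'_t\|_{\Lambda_{L/2}}\le C_mL^{-m}\qquad\text{for every }m.
\]
Each constant depends only on $m,V,W$ and finitely many of the numbers \eqref{temp} of the initial states.
\end{theorem}

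If $\omega$ is given by a density matrix on $\cF$, then $\omega_t$ is its usual Schr\"odinger evolution. So (iii) and (iv) include estimates for the $N$-body equation that are uniform in $N$.

For fermions the hypothesis involves only the one-particle density. Write $\pi(z)g(y)=e^{i\xi y}g(y-x)$ for $z=(x,\xi)$, fix $g\in C_c^\infty(\R^d)\setminus\{0\}$, and put
\[
f_\omega(z)=\omega\big(c^*(\pi(z)g)\,c(\pi(z)g)\big).
\]

\begin{corollary}[Phase-space concentration in a Fermi gas]\label{cor}
Let $d\le3$ and let $\omega$ be a Fermi state with $\sup_{x,\xi}\la\xi\ra^mf_\omega(x,\xi)<\infty$ for every $m$. Then $\omega$ is tempered, and
\[
f_{\omega_t}(x,\xi)\le C_m\la t\ra^{\theta m}\la\xi\ra^{-2m}\qquad\text{for all }m,t,x,\xi.
\]
\end{corollary}

\begin{remark}\rm
(i) In classical mechanics, the nonequilibrium dynamics of infinitely many particles was constructed by Lanford \cite{La} for $d=1$, by Fritz and Dobrushin \cite{FD} for $d=2$, and by Caglioti, Marchioro and Pulvirenti \cite{CMP} for $d=3$ and nonnegative bounded interactions of finite range. These proofs follow individual trajectories.

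(ii) For continuous quantum systems, Narnhofer and Thirring \cite{NT} and Gebert, Nachtergaele, Reschke and Sims \cite{GNRS} constructed infinite Fermi dynamics after regularizing the interaction at high momenta. See \cite{HLS} for improved bounds, and \cite{BD} for an approach through localized frames. Buchholz \cite{Bu} and Siebert \cite{Si} treat unregularized pair potentials on enlarged algebras built from the sectors of finite particle number. Ruelle \cite{Ru71} constructed the equilibrium Green's functions of dilute gases. We know of no earlier construction of the nonequilibrium dynamics of \eqref{H} at positive density without such a regularization.

(iii) The mean-field analogue is the nonlinear Schr\"odinger equation with bounded data, studied in \cite{DSS}. Global results for the integrable cubic equation on the line were recently obtained in \cite{Kl,KWXZ}, in the first of these papers for defocusing data in the Sj\"ostrand class.

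(iv) We construct an evolution of states and make no claim about automorphisms of the quasi-local $C^*$-algebra. Singular or long-range interactions and dimensions $d\ge4$ are not covered. The proof gives $\theta=1250$, which we have not tried to optimize.
\end{remark}

The core of the proof is a self-improving bound on the velocities. If all speeds are at most $R$, then the energy within reach of a point is essentially at most $R^3$. This would still allow a speed $R^{3/2}$. We show that the speeds are in fact at most $R^{0.995}$.

The use of local energies goes back to \cite{FD}, and the idea that a fast particle spends little time near slower ones is the basis of \cite{CMP}. In place of trajectories we use a functional that pairs a fast particle with the energy of all the others. It is modeled on the interaction Morawetz functional of \cite{CKSTT}. The decay of the matrix of a pseudodifferential operator \cite{Gr06,CGNR} turns this classical computation into a quantum one, with constants independent of $N$. The final step, a truncation followed by a Lieb--Robinson bound, is familiar from lattice bosons \cite{KS}.

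Section 2 collects the tools from time-frequency analysis. Section 3 proves the a priori estimates for finite systems. Section 4 passes to infinite systems, and Section 5 treats the examples and Corollary \ref{cor}.

\vskip0.3truecm
\textbf{Notation.} We put $\la x\ra=(1+|x|^2)^{1/2}$ and use the Weyl calculus in which $\xi^w=-i\nabla$. Sections 2--4 involve a parameter $\lambda$, and all estimates are asserted for large $\lambda$. The threshold for $\lambda$ and the constants in $\lesssim$ and $\asymp$ may depend on $V$, $W$, on exponents such as $m$, and on finitely many of the numbers \eqref{temp}. They never depend on $\lambda$ or $N$. By $O(\lambda^{-\infty})$ we mean $O(\lambda^{-s})$ for every $s$.

\section{Preliminaries}

\subsection{Local cosine bases}\label{seccos}
By \cite{CM} there is a real $\chi\in C_c^\infty(-\frac14,\frac54)$ such that the functions
\[
\sqrt2\,\chi(x-a)\cos\big(\pi(k+\tfrac12)(x-a)\big),\qquad a\in\Z,\ k\in\mathbb N_0,
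\]
form an orthonormal basis of $L^2(\R)$. The $\varphi_{a,k}$ are their tensor products. If $\mu>0$ satisfies $\mu(x)\asymp\mu(y)$ for $|x-y|\le1$, then for every integer $p\ge0$, and in every dimension,
\begin{equation}\label{sob}
\sum_{|\alpha|\le p}\int\mu\,|\partial^\alpha f|^2\,dx\asymp\sum_{a,k}\mu(a)\la k\ra^{2p}|\la f,\varphi_{a,k}\ra|^2 .
\end{equation}
For one inequality, differentiate the expansion of $f$ and use the bounded overlap of the supports. For the other, apply Bessel's inequality to the derivatives of the localized pieces of $f$. This is the simplest case of the description of modulation spaces by local Fourier bases \cite{GS}.

We write $\sk$ for the one-particle operator $\sk\varphi_{a,k}=\la k\ra^2\varphi_{a,k}$, and $\cK=\sum_a\cK_a$. On the $N$-particle sector, $\cK=\sum_j\sk_j\ge N$.

\subsection{Pseudodifferential operators and the Husimi measure}
Let $g_\lambda(y)=(\lambda^2/\pi)^{d/4}e^{-\lambda^2|y|^2/2}$. A density matrix $\rho$ on $\cF$ defines a probability measure on $\bigsqcup_N\R^{2dN}$, its Husimi measure. In the $N$-particle sector it has the density
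\[
(2\pi)^{-dN}\la\rho_N\,\pi(z)g_\lambda^{\otimes N},\pi(z)g_\lambda^{\otimes N}\ra,\qquad z=(x_j,\xi_j)_{j\le N},
\]
where $\rho_N$ is the block of $\rho$ in that sector. For a function $F$ on $\bigsqcup_N\R^{2dN}$ we denote its integral by $\bE[F]$, and we put $\bQ[F]=\sum_N\Tr(\rho_NF^w)$. A subscript $t$ refers to $\rho_t=e^{-itH}\rho e^{itH}$.

All $\rho_N$ below are mixtures of vectors in $H^\infty(\R^{dN})$, a space which $e^{-itH}$ preserves. Identities and inequalities are proved for these vectors and then summed. The symmetry of the vectors plays no role before Section \ref{secinf}.

\begin{definition}
We write $F\in\Gamma(M)$ if in every sector there are functions $F_\iota$ and $M_\iota>0$ with $F=\sum_\iota F_\iota$ and $\sum_\iota M_\iota\le CM$, such that each pair $F_\iota,M_\iota$ depends on at most $C$ particles and
\begin{gather*}
|\partial_x^\alpha\partial_\xi^\beta F_\iota|\le C_{\alpha\beta}\lambda^{-2|\beta|}M_\iota,\\
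M_\iota(x+y,\xi+\eta)\le C(1+|y|+\lambda^{-2}|\eta|)^C\,M_\iota(x,\xi).
\end{gather*}
The constants are independent of $\lambda$, $N$ and $\iota$.
\end{definition}

These classes can be added and multiplied: $\Gamma(M)\Gamma(M')\subset\Gamma(MM')$. In each sector our weights $M$ will be bounded by a polynomial in $\xi$. Throughout the paper,
\begin{gather*}
v_j=(\lambda^4+|\xi_j|^2)^{1/2},\qquad v_{jl}=(\lambda^4+|\xi_j-\xi_l|^2)^{1/2},\\
\kappa(x)=\la x\ra^{-10},\qquad n_j=\sum_l\kappa(x_j-x_l)\ge1 .
\end{gather*}
A monomial of degree at most $p$ in $\xi_j$ belongs to $\Gamma(v_j^p)$. The sum over $l\ne j$ of any fixed derivative of $W$ at $x_j-x_l$ belongs to $\Gamma(n_j)$.

\begin{lemma}\label{comp}
If $F\in\Gamma(M)$, then $|\bQ[F]-\bE[F]|\lesssim\lambda^{-1}\bE[M]$. In particular $|\bQ[F]|\lesssim\bE[M]$.
\end{lemma}

\begin{proof}
It suffices to treat one term, so let $F$ and $M$ depend on a bounded number of particles. We regard a wave function $\psi$ as a function of these particles with values in $L^2$ of the others. The squared norm of $V_g\psi(z)=\la\psi,\pi(z)g\ra$ is then, up to a constant, a marginal of the Husimi density.

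After the symplectic dilation $(x,\xi)\mapsto(\lambda x,\xi/\lambda)$, the window $g$ is the standard Gaussian, $M$ is polynomially moderate uniformly in $\lambda$, and all derivatives of $F$ of positive order are $O(\lambda^{-1}M)$. Let $G$ be the Wigner distribution of $g$, with integral one. Then $\bE[F]=\bQ[F*G]$, and $\sigma=F-F*G$ is $O(\lambda^{-1}M)$ together with all its derivatives.

By \cite[Lemma 3.1]{Gr06}, the modulus of $\la\sigma^w\pi(z)g,\pi(z')g\ra$ is a constant times that of the short-time Fourier transform of $\sigma$ with window $G$, taken at the position $(z+z')/2$ and at a frequency of length $|z-z'|$. Integration by parts gives, for every $s$,
\[
|\la\sigma^w\pi(z)g,\pi(z')g\ra|\lesssim\lambda^{-1}M(z)^{1/2}M(z')^{1/2}\la z-z'\ra^{-s}.
\]
The inversion formula for $V_g$ and Schur's test now yield
\[
|\la\sigma^w\psi,\psi\ra|\lesssim\lambda^{-1}\int M(z)\|V_g\psi(z)\|^2\,dz .\qedhere
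\]
\end{proof}

Let $U$ be the total potential energy in \eqref{H}, and let
\[
\dot F=\sum_j\big(\xi_j\cdot\partial_{x_j}F-\partial_{x_j}U\cdot\partial_{\xi_j}F\big)
\]
be the derivative along the classical flow. If $F$ is a polynomial in $\xi$ with coefficients in $C_b^\infty$, the Moyal expansion is finite and gives
\begin{equation}\label{moyal}
\frac{d}{dt}\bQ_t[F]=\bQ_t[\dot F+\cR F],
\end{equation}
where, with numerical constants $c_\alpha$,
\[
\cR F=\sum_{|\alpha|\ge3}c_\alpha\Big(\sum_j\partial^\alpha V(x_j)\,\partial_{\xi_j}^\alpha F+\sum_{j<l}\partial^\alpha W(x_j-x_l)\,(\partial_{\xi_j}-\partial_{\xi_l})^\alpha F\Big).
\]

The next lemma compares the Husimi measure with the occupation numbers.

\begin{lemma}\label{transfer}
Let $\mu=1$, or let $\mu$ be a translate of $\kappa$. Put $\cK_\mu=\sum_a\mu(a)\cK_a$ and $Y_\mu=\sum_j\mu(x_j)v_j^2$. Then for every $m\in\mathbb N$,
\[
\Tr(\rho\cK_\mu^m)\lesssim\bE[Y_\mu^m]\lesssim\lambda^{4m}\Tr(\rho\cK_\mu^m).
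\]
\end{lemma}

\begin{proof}
Let $\sk_\mu\varphi_{a,k}=\mu(a)\la k\ra^2\varphi_{a,k}$, and let $T_p$ be the one-particle operator whose expectation is $\bE[\mu^pv^{2p}]$. The quadratic form
\[
\sum_{|\alpha|\le p}\lambda^{4(p-|\alpha|)}\int\mu^p|\partial^\alpha f|^2\,dx
\]
has a Weyl symbol which lies in $\Gamma(\mu^pv^{2p})$ and is comparable to $\mu^pv^{2p}$. By Lemma \ref{comp} this form is comparable to $T_p$. So \eqref{sob} gives $\sk_\mu^p\lesssim T_p\lesssim\lambda^{4p}\sk_\mu^p$.

Expand $Y_\mu^m$ and $\cK_\mu^m=(\sum_j(\sk_\mu)_j)^m$, and collect equal particle labels. The corresponding terms are the expectations of $T_{p_1}\otimes\dots\otimes T_{p_r}$ and of $\sk_\mu^{p_1}\otimes\dots\otimes\sk_\mu^{p_r}$, acting on distinct particles, with $\sum p_s=m$. Inequalities between positive operators are preserved by tensor products, and the claim follows.
\end{proof}

\subsection{Superstable potentials}
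Let $\nu_a$ be the number of points $x_j$ in $a+[0,1)^d$. We split the potential energy as $U=\sum_ju_j$, with
\[
u_j=V(x_j)+\tfrac12\sum_{l\ne j}W(x_j-x_l)\in\Gamma(n_j).
\]

\begin{lemma}\label{stab}
Let $\mu>0$ satisfy $\mu(x)\lesssim\la x-y\ra^6\mu(y)$ and $|\nabla\mu|\lesssim\lambda^{-1}\mu$. Then
\begin{gather}
\max_j\mu(x_j)n_j^2\lesssim\sum_a\mu(a)\nu_a^2\asymp\sum_j\mu(x_j)n_j,\label{dens}\\
\sum_j\mu(x_j)u_j\ge c\sum_j\mu(x_j)n_j-C\sum_j\mu(x_j).\label{wss}
\end{gather}
\end{lemma}

\begin{proof}
We have $n_j\asymp\sum_a\kappa(x_j-a)\nu_a$ and $\sum_a\mu(a)\kappa(a-a')\lesssim\mu(a')$, because $10-6>d$. Thus \eqref{dens} follows from the Cauchy--Schwarz inequality and from $\nu_a\nu_{a'}\le\nu_a^2+\nu_{a'}^2$.

For \eqref{wss}, apply \eqref{ss} to the points in the cube $y+[0,\lambda^{1/2}]^d$, multiply by $\lambda^{-d/2}\mu(y)$ and integrate in $y$. A pair $(j,l)$ at bounded distance receives the weight $\mu(x_j)(1+O(\lambda^{-1/2}))$. Hence
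\begin{multline*}
\sum_{j\ne l}\mu(x_j)W(x_j-x_l)\\
\ge c\sum_a\mu(a)\nu_a^2-C\sum_j\mu(x_j)-C\lambda^{-1/2}\sum_j\mu(x_j)n_j .
\end{multline*}
Now use \eqref{dens} and the boundedness of $V$.
\end{proof}

\section{Properties of finite systems}

From now on $\theta=1250$ and $L=\lambda^\theta$. The aim of this section is the following estimate. It says that local quantities stay far below the size $L$ of the system.

\begin{proposition}\label{apriori}
Let $\rho$ be a density matrix on $\cF_\Lambda\subset\cF$, where $\Lambda$ lies in a cube of side $4L$, and assume the bounds \eqref{temp}. Then for every $m$,
\[
\sup_{|t|\le\lambda}\ \sup_a\Tr(\rho_t\cK_a^m)\lesssim\lambda^{609m}.
\]
\end{proposition}

Complex conjugation commutes with $H$ and $\cK_a$, so we only consider $0\le t\le\lambda$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has Husimi measure $O(\lambda^{-\infty})$, uniformly for these $t$.

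We first record the information at time zero. Write $Y_a=\sum_j\kappa(x_j-a)v_j^2$. Lemma \ref{transfer} and Jensen's inequality give $\sum_a\bE_0[Y_a^m]\lesssim\lambda^{4m}L^3$. Therefore
\begin{equation}\label{init}
\max_aY_a\le\lambda^5\qquad\text{w.o.p.\ at }t=0.
\end{equation}
Next let $M_\infty=\sum_j(v_j^2+n_j)$. Since $M_\infty\le2(\sum_jv_j^2)^2$, Lemma \ref{transfer} also gives
\begin{equation}\label{init2}
\bE_0[M_\infty^m]\lesssim\lambda^{C_1m},\qquad C_1=8+6\theta .
\end{equation}

The energy of the particle $j$ is $e_j=\frac12v_j^2+u_j$. It satisfies
\begin{equation}\label{current}
\dot e_j=\sum_{l\ne j}J_{jl},\qquad J_{jl}=-\tfrac12\nabla W(x_j-x_l)\cdot(\xi_j+\xi_l)=-J_{lj}.
\end{equation}
Given $R\ge1$, we set
\begin{gather*}
S=\lambda R,\qquad E=\lambda^9R^3,\qquad w(x)=\la x/S\ra^{-4},\\
M_y=\sum_jw(x_j-y)(v_j^2+n_j).
\end{gather*}

\begin{lemma}[Local energy]\label{energy}
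(i) For every $m$ and $0\le t\le\lambda$ we have $\bE_t[M_\infty^m]\lesssim\lambda^{C_1m}$.

(ii) Let $1\le R\le\lambda^{C_1}$, and assume that $\max_jv_j\le R$ w.o.p. Then w.o.p.
\begin{equation}\label{good}
\max_jv_j\le R,\qquad\sup_{y\in\R^d}M_y\lesssim E,\qquad\max_jn_j\lesssim E^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $w_j=w(x_j-y)$ and $\cE_y=\sum_jw_je_j$. Then $\cE_y\in\Gamma(M_y)$, and $\cE_y\asymp M_y$ by \eqref{wss}. So Lemma \ref{comp} gives
\begin{equation}\label{garding}
\bQ_t[\cE_y^m]\asymp\bE_t[M_y^m].
\end{equation}
By \eqref{current},
\[
\dot\cE_y=\sum_j(\xi_j\cdot\nabla w_j)e_j+\tfrac12\sum_{j\ne l}(w_j-w_l)J_{jl}\in\Gamma\big(S^{-1}M_y\max_jv_j\big).
\]
Here we used that derivatives of $w$ of positive order are $O(w/S)$, and that $w_j\asymp w_l$ when $x_j-x_l$ lies in the support of $W$.

In each term of $\cR(\cE_y^m)$, at least three derivatives in $\xi_j,\xi_l$ fall on $q\ge2$ of the factors $\cE_y$. The product of the differentiated factors has degree at most $2q-3$ in $\xi$. Hence
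\[
\cR(\cE_y^m)\in\Gamma\Big(\sum_{q=2}^m\sum_jn_jw_j^qv_j^{2q-3}M_y^{m-q}\Big)\subset\Gamma(\lambda^{-2}M_y^m),
\]
because $w_jv_j^2\le M_y$, $v_j\ge\lambda^2$ and $\sum_jw_jn_j\le M_y$. By \eqref{moyal} and Lemma \ref{comp},
\begin{equation}\label{dE}
\Big|\frac d{dt}\bQ_t[\cE_y^m]\Big|\lesssim\bE_t\big[(S^{-1}\max_jv_j+\lambda^{-2})M_y^m\big].
\end{equation}

The same computation applies with $w\equiv1$, and then the term with $S^{-1}$ is absent. Gronwall's lemma, \eqref{garding} and \eqref{init2} prove (i). By (i) and the Cauchy--Schwarz inequality, a quantity bounded by a power of $\lambda+M_\infty$ contributes only $O(\lambda^{-\infty})$ outside an event of overwhelming probability. We use this without further mention.

For (ii), sum \eqref{dE} over $y\in S\Z^d$ and note that $\sum_yM_y\lesssim M_\infty$. Since $R/S=\lambda^{-1}$, Gronwall's lemma gives
\[
\bE_t\Big[\sum_yM_y^m\Big]\lesssim\bE_0\Big[\sum_yM_y^m\Big]+O(\lambda^{-\infty}).
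\]
On the event \eqref{init} we have $n_j\lesssim\lambda$ and $M_y\lesssim\lambda^5S^d\le\lambda^8R^3$. So the right-hand side is $\lesssim(\lambda^8R^3)^{m-1}\lambda^{C_1}$. As $m$ is arbitrary, Markov's inequality shows that w.o.p.\ $M_y\le E$ for all $y\in S\Z^d$. Every other $M_y$ is comparable to one of these. Finally $n_j^2\lesssim M_{x_j}$ by \eqref{dens}.
\end{proof}

The next lemma is the main step.

\begin{lemma}[Improvement of the speed]\label{speed}
Let $\lambda^{200}\le R\le\lambda^{C_1}$. If $\max_jv_j\le R$ w.o.p., then $\max_jv_j\le R^{0.995}$ w.o.p.
\end{lemma}

\begin{proof}
Let $\Omega$ be the event \eqref{good} and fix $m\ge3$. We estimate the expectation of $\Phi=\sum_iv_i^{2m}$ after adding two corrections to it. Write $\kappa_{il}=\kappa(x_i-x_l)$, and similarly for other functions of $x_i-x_l$. Both corrections are governed by the quantity
\[
D_i=v_i^2n_i^2+\sum_l\kappa_{il}v_l^2v_{il}^2 .
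\]

\emph{Step 1: The potential energy of a fast particle.} Let
\[
U_i=V(x_i)+\sum_{l\ne i}W_{il},\qquad F_i=\dot\xi_i=-\partial_{x_i}U_i .
\]
Both belong to $\Gamma(n_i)$, and $\dot U_i=-F_i\cdot\xi_i-\sum_{l\ne i}\nabla W_{il}\cdot\xi_l$. Put
\[
\Phi_1=\sum_i\big(v_i^{2m}+2m\,v_i^{2m-2}U_i\big).
\]
The terms $2mv_i^{2m-2}\xi_i\cdot F_i$ cancel in $\dot\Phi_1$. Since $\nabla W$ is odd, what remains is
\[
\dot\Phi_1=-m\sum_{i\ne l}\nabla W_{il}\cdot p_{il}+2m\sum_iU_i\,F_i\cdot\partial_{\xi_i}(v_i^{2m-2}),
\]
where $p_{il}=v_i^{2m-2}\xi_l-v_l^{2m-2}\xi_i$.

Suppose that $v_l\le v_i$. Then $|p_{il}|\lesssim v_i^{2m-2}v_l$. Also $|p_{il}|\lesssim v_i^{2m-2}v_{il}$, because $p_{il}$ vanishes for $\xi_i=\xi_l$. As $v_i\le v_l+v_{il}$, we obtain
\[
|p_{il}|\lesssim v_i^{2m-2}\min(v_l,v_{il})\lesssim v_i^{2m-3}v_lv_{il}.
\]
A derivative of $p_{il}$ of order $|\beta|\ge1$ is $O(v_i^{2m-1-|\beta|})$. This is $O(\lambda^{-2|\beta|}v_i^{2m-3}v_lv_{il})$, since $\min(v_l,v_{il})\ge\lambda^2$. Exchanging $i$ and $l$ in the other case, we conclude that
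\[
p_{il}\in\Gamma\big(v_{il}(v_i^{2m-3}v_l+v_l^{2m-3}v_i)\big).
\]
The second sum in $\dot\Phi_1$ and the whole of $\cR\Phi_1$ belong to $\Gamma(\sum_iv_i^{2m-3}n_i^2)$. Moreover $n_i\le D_i^{1/2}/v_i$, so that
\[
\sum_l\kappa_{il}v_lv_{il}\le n_i^{1/2}D_i^{1/2}\le v_i^{-1/2}D_i^{3/4}.
\]
By \eqref{moyal} and Lemma \ref{comp},
\begin{equation}\label{dPhi}
\frac d{dt}\bQ_t[\Phi_1]\lesssim\bE_t\Big[\sum_iv_i^{2m}\big(v_i^{-7/2}D_i^{3/4}+v_i^{-5}D_i\big)\Big].
\end{equation}

\emph{Step 2: The interaction functional.} Fix a coordinate $r\in\{1,\dots,d\}$, which we write as a superscript. Define $v_i^r$ and $v_{ij}^r$ like $v_i$ and $v_{ij}$, using only the $r$-th component of the momenta. Let
\[
b(x)=\arctan(x^r/\lambda)\,w(x),\qquad\mu(x)=\la x^r/\lambda\ra^{-2}w(x).
\]
Then $b\in\Gamma(w)$ and $b(0)=0$. The gradient of $b$ is $\lambda^{-1}\mu$ times the $r$-th unit vector, plus a term in $\Gamma(w/S)$. The weight $\mu$ satisfies the hypotheses of Lemma \ref{stab}, and $\kappa\le\mu\le w$. Put
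\[
I_i=\sum_jb_{ij}\big(\xi_i^re_j-\tfrac12v_j^2\xi_j^r\big)=\sum_jb_{ij}\big(\tfrac12v_j^2(\xi_i^r-\xi_j^r)+\xi_i^ru_j\big).
\]
We have
\begin{equation}\label{Isize}
I_i\in\Gamma(B_i),\qquad B_i=\sum_jw_{ij}(v_i+v_j)(v_j^2+n_j),
\end{equation}
and $B_i\lesssim RE$ on $\Omega$. Differentiation along the flow and \eqref{current} give
\begin{align*}
\dot I_i={}&\sum_j\nabla b_{ij}\cdot(\xi_i-\xi_j)\big(\tfrac12v_j^2(\xi_i^r-\xi_j^r)+\xi_i^ru_j\big)\\
&+\tfrac12\xi_i^r\sum_{j\ne l}(b_{ij}-b_{il})J_{jl}+F_i^r\sum_jb_{ij}e_j
-\tfrac12\sum_jb_{ij}F_j\cdot\partial_{\xi_j}(v_j^2\xi_j^r).
\end{align*}
The first line contains the main term $\lambda^{-1}G_i$, where
\begin{align*}
G_i&=\sum_j\mu_{ij}\big(\tfrac12v_j^2(\xi_i^r-\xi_j^r)^2+(\xi_i^r)^2u_j\big)\in\Gamma(\tilde G_i),\\
\tilde G_i&=\sum_j\mu_{ij}\big(v_j^2(v_{ij}^r)^2+(v_i^r)^2n_j\big).
\end{align*}
The other terms form an element of $\Gamma(A_i)$, with
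\begin{align*}
A_i={}&\lambda^{-1}v_i^r\sum_j\mu_{ij}v_jn_j+S^{-1}\sum_jw_{ij}(v_i+v_j)^2(v_j^2+n_j)\\
&+n_iM_{x_i}+\sum_jw_{ij}v_j^2n_j .
\end{align*}
The first sum in $A_i$ accounts for the cross term $\lambda^{-1}\mu_{ij}\xi_i^r\xi_j^ru_j$ and for the part of $b_{ij}-b_{il}$ that comes from the arctangent. The second accounts for the derivatives of $w$. The last two account for the forces $F_i$ and $F_j$.

\emph{Step 3: Positivity.} By \eqref{dens},
\[
\sum_j\mu_{ij}\lesssim\epsilon\sum_j\mu_{ij}n_j+\epsilon^{-1}\sum_a\mu(x_i-a)\qquad(\epsilon>0),
\]
and the last sum is $O(\lambda S^2)$ because $d\le3$. So \eqref{wss} yields
\[
\sum_j\mu_{ij}u_j\ge c\sum_j\mu_{ij}n_j-C\lambda S^2.
\]
On $\Omega$ it follows that
\[
G_i\ge c\tilde G_i-C(\lambda^4E+\lambda S^2R^2)\ge c\tilde G_i-CE^{3/2}.
\]
Also $\lambda^{-1}v_i^rv_j\le\lambda^{-2}(v_i^r)^2+v_j^2$, and hence, on $\Omega$,
\[
A_i\lesssim\lambda^{-2}\tilde G_i+S^{-1}R^2E+E^{3/2}\lesssim\lambda^{-2}\tilde G_i+E^{3/2}.
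\]

Now consider $v_i^{2m}I_i$. The term in which the flow differentiates $v_i^{2m}$ lies in $\Gamma(v_i^{2m-1}n_iB_i)$. So do the terms of $\cR(v_i^{2m}I_i)$ that contain a derivative in $\xi_i$. In the other terms of $\cR(v_i^{2m}I_i)$, three derivatives fall on $v_j^2\xi_j^r$, and their sum lies in $\Gamma(v_i^{2m}\sum_jw_{ij}n_j)$. On $\Omega$ both weights are $\lesssim v_i^{2m}(R/v_i)E^{3/2}$.

Let $\Psi$ be the sum of $v_i^{2m}I_i$ over $i$ and over the $d$ choices of $r$. By \eqref{dens} and $\mu\ge\kappa$, the sum of $\tilde G_i$ over $r$ is $\gtrsim D_i$. We apply Lemma \ref{comp} to the main term and to the errors. Both produce a multiple of $\lambda^{-2}v_i^{2m}\tilde G_i$, which is absorbed by $c\lambda^{-1}v_i^{2m}\tilde G_i$. The result is
\begin{equation}\label{dPsi}
\frac d{dt}\bQ_t[\Psi]\ge\bE_t\Big[1_\Omega\sum_iv_i^{2m}\Big(\frac c\lambda D_i-C\frac R{v_i}E^{3/2}\Big)\Big]-O(\lambda^{-\infty}).
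\end{equation}

\emph{Step 4: Choice of the parameters.} Put
\[
P=R^{0.99},\qquad\gamma=R^{-4.6},\qquad\Xi=\Phi_1-\gamma\Psi .
\]
Consider a particle with $v_i\ge P$. We have $v_i^{-5}\le R^{-4.95}=o(\gamma/\lambda)$. By Young's inequality,
\[
C\big(v_i^{-7/2}D_i^{3/4}+v_i^{-5}D_i\big)-\frac{c\gamma}\lambda D_i\le C'\Big(\frac\lambda\gamma\Big)^3P^{-14}=C'\lambda^3R^{-0.06}.
\]
Furthermore $\gamma(R/v_i)E^{3/2}\le\lambda^{13.5}R^{-0.09}$. Since $R\ge\lambda^{200}$, both bounds are $O(\lambda^{-1})$.

The particles with $v_i<P$ contribute at most $C\lambda^{C_2}P^{2m}$ to \eqref{dPhi} and \eqref{dPsi}, where $C_2$ does not depend on $m$. Indeed $D_i\lesssim R^2E$ on $\Omega$, and $\bE_t[N]\lesssim L^3$. Therefore
\begin{equation}\label{dXi}
\frac d{dt}\bQ_t[\Xi]\le C\lambda^{-1}\bE_t[\Phi]+C\lambda^{C_2}P^{2m}.
\end{equation}

By \eqref{Isize}, $\Xi-\Phi\in\Gamma(\sum_iv_i^{2m}(n_iv_i^{-2}+\gamma B_i))$. On $\Omega$ and for $v_i\ge P$,
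\[
n_iv_i^{-2}+\gamma B_i\lesssim E^{1/2}P^{-2}+\gamma RE\lesssim\lambda^{-1}.
\]
We treat the slow particles as before and use Lemma \ref{comp} to obtain
\[
|\bQ_t[\Xi]-\bE_t[\Phi]|\le\tfrac12\bE_t[\Phi]+C\lambda^{C_2}P^{2m}.
\]
By \eqref{init}, at time zero all $v_i\le P$ w.o.p., so $\bE_0[\Phi]\lesssim\lambda^{C_2}P^{2m}$. Integrating \eqref{dXi} and applying Gronwall's lemma, we find
\[
\bE_t[\Phi]\lesssim\lambda^{C_2+1}P^{2m},\qquad0\le t\le\lambda .
\]
Since $m$ is arbitrary, Markov's inequality gives $\max_iv_i\le\lambda P\le R^{0.995}$ w.o.p.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
By Lemma \ref{energy}(i), $\max_jv_j\le\lambda^{C_1}$ w.o.p. After a fixed finite number of applications of Lemma \ref{speed}, we have $\max_jv_j\le\lambda^{200}$ w.o.p. Lemma \ref{energy}(ii) with $R=\lambda^{200}$ then gives $Y_a\le M_a\lesssim\lambda^{609}$ w.o.p. Hence $\bE_t[Y_a^m]\lesssim\lambda^{609m}$, and Lemma \ref{transfer} finishes the proof.
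\end{proof}

\section{Application to infinite systems}\label{secinf}

Let $\mathfrak p_a$ be the projection onto $\fh_{\{a\}}$. We decompose the one-body and two-body parts of $H$ into the blocks
\[
\mathfrak p_{a_1}\big(-\tfrac12\Delta+V\big)\mathfrak p_{a_2},\qquad(\mathfrak p_{a_1}\otimes\mathfrak p_{a_2})\,W\,(\mathfrak p_{a_3}\otimes\mathfrak p_{a_4}).
\]
For $Z\subset\Z^d$, let $H_Z$ be the second quantization of the sum of the blocks whose indices form exactly the set $Z$. It is a symmetric, number-conserving operator in $\cF_Z$. Because $\chi$ and $W$ have compact support, $H_Z=0$ unless the diameter of $Z$ is at most a fixed $r_0$.

Put $\cK_Z=\sum_{a\in Z}\cK_a$ and $\Pi_Z=1(\cK_Z\le K)$, where $K\ge1$. The truncated terms are $\tilde H_Z=\Pi_ZH_Z\Pi_Z\in\fA_Z$.

\begin{lemma}\label{trunc}
For all $m\ge0$, all $K\geq 1$ and $\phi\in\cF_Z$,
\begin{gather*}
\|\cK_Z^mH_Z\phi\|\lesssim\|\cK_Z^{m+2}\phi\|,\qquad\|\tilde H_Z\|\lesssim K^2,\\
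\|(H_Z-\tilde H_Z)\phi\|\lesssim K^{-m}\|\cK_Z^{m+2}\phi\|.
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{sob} in dimensions $d$ and $2d$, a one-body block $T$ and a two-body block $T'$ satisfy
\[
\|\sk^mTf\|\lesssim\|\sk^{m+1}f\|,\qquad\|(\sk_1+\sk_2)^mT'f\|\lesssim\|(\sk_1+\sk_2)^mf\|.
\]
On the $N$-particle sector of $\cF_Z$, each block commutes with the operators $\sk_j$ of the other particles. Thus
\[
\|\cK_Z^mH_Z\phi\|\lesssim N\|\cK_Z^{m+1}\phi\|+N^2\|\cK_Z^m\phi\|,
\]
and $N\le\cK_Z$ gives the first estimate. The second is the case $m=0$. For the third, write $H_Z-\tilde H_Z=(1-\Pi_Z)H_Z+\Pi_ZH_Z(1-\Pi_Z)$.
\end{proof}

For $A\in\fA_X$ and a tempered state $\omega$, the commutator in \eqref{vN} is defined by
\[
\omega([H,A])=\sum_{Z\cap X\ne\emptyset}\big(\omega(H_ZA)-\omega(AH_Z)\big).
\]
By Lemma \ref{trunc} this is bounded by $C|X|\,\|A\|$. It is also the limit, as $K\to\infty$, of the same expression with $\tilde H_Z$ in place of $H_Z$, uniformly over states with common bounds \eqref{temp}. In particular, a tempered solution is locally Lipschitz in $t$ for each $\|\cdot\|_X$.

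The finite systems of Proposition \ref{apriori} satisfy \eqref{vN}. Indeed, $\Tr(\rho_t\cK^m)$ is locally bounded by Lemmas \ref{energy}(i) and \ref{transfer}. On the domain of $\cK^2$ we have $\sum_{Z\subset\Lambda}H_Z\to H$ strongly as $\Lambda\uparrow\Z^d$, by \eqref{sob} and the proof of Lemma \ref{trunc}. The terms with $Z\cap X=\emptyset$ commute with $A$.

Now take $K=\lambda^{610}$, and let
\[
\tilde H=\sum_{Z\subset\Lambda_L}\tilde H_Z,\qquad\tau_t(A)=e^{it\tilde H}Ae^{-it\tilde H}.
\]
We use the Lieb--Robinson bound in the following standard form (\cite{LR}; see \cite{NSY} for fermions). If the terms $\tilde H_Z$ have norm at most $J$ and diameter at most $r_0$, then for $A\in\fA_X$ and $A'\in\fA_{X'}$,
\begin{equation}\label{LR}
\|[\tau_t(A),A']\|\le C\|A\|\,\|A'\|\,|X|\,e^{CJ|t|-\operatorname{dist}(X,X')},
\end{equation}
with $C=C(d,r_0)$. Its proof uses only that observables with disjoint supports commute, so the dimension of the spaces $\cF_{\{a\}}$ is irrelevant.

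\begin{lemma}\label{local}
Let $|t|\le\lambda$. Suppose that, for $s$ between $0$ and $t$, the states $\omega_s$ solve \eqref{vN} and satisfy $\sup_a\omega_s(\cK_a^m)\lesssim\lambda^{609m}$ for every $m$. Then for $A\in\fA_{\Lambda_{L/2}}$ with $\|A\|\le1$,
\[
\omega_t(A)=\omega_0(\tau_t(A))+O(\lambda^{-\infty}).
\]
\end{lemma}

\begin{proof}
The observable $A_s=\tau_{t-s}(A)$ belongs to $\fA_{\Lambda_L}$ and is differentiable in norm. By \eqref{vN},
\[
\frac d{ds}\omega_s(A_s)=i\sum_{Z\cap\Lambda_L\ne\emptyset}\omega_s([H_Z-\tilde H_Z,A_s])+i\sum_{\substack{Z\cap\Lambda_L\ne\emptyset\\ Z\not\subset\Lambda_L}}\omega_s([\tilde H_Z,A_s]).
\]
There are $O(L^3)$ terms. By the Cauchy--Schwarz inequality and Lemma \ref{trunc}, each term of the first sum is
\[
\lesssim K^{-m}\lambda^{609(m+2)}=\lambda^{1218-m}
\]
for every $m$. In the second sum, $Z$ is at distance at least $L/3=\lambda^{1250}/3$ from $\Lambda_{L/2}$, while $J|t|\lesssim K^2\lambda=\lambda^{1221}$. By \eqref{LR} this sum is exponentially small. Integration in $s$ proves the lemma.
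\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
All the density matrices $\rho_\Lambda$ satisfy \eqref{temp} with the constants of $\omega$.

\emph{Step 1: Convergence.} Let $\Lambda$ be finite and $|t|\le\lambda=L^{1/\theta}$. The density matrices $\rho_{\Lambda\cap\Lambda_L}$ and $\rho_{\Lambda\cap\Lambda_{2L}}$ agree on $\fA_{\Lambda_L}$. By Proposition \ref{apriori}, Lemma \ref{local} applies to the evolutions of both. These therefore differ by $O(L^{-\infty})$ in $\|\cdot\|_{\Lambda_{L/2}}$. We use this with $L,2L,4L,\dots$ and sum, to get
\begin{equation}\label{cauchy}
\|\rho_{\Lambda,t}-\rho_{\Lambda\cap\Lambda_L,t}\|_{\Lambda_{L/2}}\le C_mL^{-m},\qquad|t|\le L^{1/\theta},
\end{equation}
for every $m$, uniformly in $\Lambda$. This proves (i). Letting $\Lambda\uparrow\Z^d$ in \eqref{cauchy}, we also see that $\omega_t$ is within $C_mL^{-m}$ of $\rho_{\Lambda_L,t}$ on $\fA_{\Lambda_{L/2}}$. This proves (iv).

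\emph{Step 2: Moments.} Proposition \ref{apriori} and Markov's inequality show that the event $\cK_0>\lambda^{610}$ has probability $O(\lambda^{-\infty})$ in the state $\rho_{\Lambda\cap\Lambda_L,t}$. By \eqref{cauchy} the same is true in the state $\rho_{\Lambda,t}$, for all large $\lambda\ge|t|$. Integration of this tail bound gives
\[
\Tr(\rho_{\Lambda,t}\cK_0^m)\le C_m\la t\ra^{610m},
\]
uniformly in $\Lambda$. The hypotheses are invariant under translations, so $0$ may be replaced by any $a\in\Z^d$. The bound passes to $\omega_t$ by lower semicontinuity, and (iii) follows.

\emph{Step 3: The equation.} Each $\rho_{\Lambda,t}$ satisfies \eqref{vN}. By Step 2 and the remarks after Lemma \ref{trunc}, we may let $\Lambda\uparrow\Z^d$ in this equation. So $\omega_t$ is a tempered solution.

Conversely, fix $t$. Any tempered solution with initial state $\omega$ satisfies the hypotheses of Lemma \ref{local} for all large $\lambda$. Its value on a local observable $A$ is therefore $\lim_{\lambda\to\infty}\omega(\tau_t(A))$. This proves uniqueness, and the group law follows from it.
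\end{proof}

If $\omega$ is given by a density matrix $\rho$ on $\cF$, then $\rho_\Lambda\to\rho$ in trace norm. Hence $\omega_t$ is given by $e^{-itH}\rho e^{itH}$, as stated in the introduction.

\section{Tempered states in phase space}

Finally we relate Definition \ref{deftemp} to the one-particle density.

\begin{proposition}\label{examples}
Let $\omega$ be a state such that
\begin{equation}\label{occ}
\sup_{a,k}\la k\ra^m\omega(\cN_{a,k})<\infty\qquad\text{for every }m.
\end{equation}
Then $\omega$ is tempered in each of the following cases: $\omega$ is a Fermi state; $\omega$ is a gauge-invariant quasi-free Bose state; $\omega$ is a coherent state.
\end{proposition}

\begin{proof}
In the three cases, $\cN_{a,k}$ has a Bernoulli, a geometric and a Poisson distribution. If $\nu$ is its mean, then $\omega(\cN_{a,k}^m)\le C_m(\nu+\nu^m)$. By Minkowski's inequality,
\[
\omega(\cK_a^m)^{1/m}\le\sum_k\la k\ra^2\,\omega(\cN_{a,k}^m)^{1/m},
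\]
which is bounded uniformly in $a$.
\end{proof}

For a translation-invariant quasi-free state with momentum distribution $h(\xi)$, the mean $\omega(\cN_{a,k})$ is a constant times $\int h\,|\hat\varphi_{a,k}|^2\,d\xi$. So \eqref{occ} holds if $h$ is bounded and rapidly decreasing. For the coherent state with wave function $u$, the mean is $|\la u,\varphi_{a,k}\ra|^2$, and \eqref{occ} holds if $u\in C_b^\infty$. This covers the examples in the introduction.

\begin{proof}[Proof of Corollary \ref{cor}]
For a Fermi state, $q_\omega(f)=\omega(c^*(f)c(f))^{1/2}$ is a seminorm bounded by $\|f\|_2$. Put $\xi_+=(|\xi^1|,\dots,|\xi^d|)$. Integration by parts gives, for every $s$,
\begin{equation}\label{cross}
|\la\pi(x,\xi)g,\varphi_{a,k}\ra|\le C_s\la x-a\ra^{-s}\la\xi_+-\pi k\ra^{-s}.
\end{equation}
Expand $\varphi_{a,k}$ by the inversion formula for the short-time Fourier transform, and apply the triangle inequality for $q_\omega$. By \eqref{cross} and the hypothesis on $f_\omega$, we get \eqref{occ}. So $\omega$ is tempered by Proposition \ref{examples}.

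Since $\la k\ra^{2m}\cN_{a,k}\le\cK_a^m$, Theorem \ref{main}(iii) gives
\[
q_{\omega_t}(\varphi_{a,k})\le C_m\la t\ra^{\theta m/2}\la k\ra^{-m}.
\]
Now expand $\pi(x,\xi)g$ in the basis $\varphi_{a,k}$ and use \eqref{cross} again. The result is $q_{\omega_t}(\pi(x,\xi)g)\le C_m\la t\ra^{\theta m/2}\la\xi\ra^{-m}$, which is the assertion.
\end{proof}

\end{document}
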